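\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}
\newcommand{\hK}{\widehat K}\newcommand{\hH}{\widehat H}
\newcommand{\hCH}{\widehat{\mathrm{CH}}}
\newcommand{\ch}{\mathrm{ch}}\newcommand{\Td}{\mathrm{Td}}
\newcommand{\id}{\mathrm{id}}\newcommand{\im}{\mathrm{im}}
\newcommand{\tr}{\mathrm{tr}}\newcommand{\Map}{\mathrm{Map}}

\title{Analytic torsion, differential motivic transfers, and the arithmetic Riemann--Roch theorem for higher algebraic $K$-theory}
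\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the arithmetic Grothendieck--Riemann--Roch theorem for all higher $K$-groups. It has the form of an index theorem in differential algebraic $K$-theory. For a flat, projective, generically smooth morphism of regular arithmetic varieties, the direct image defined by holomorphic analytic torsion equals a motivic transfer twisted by the arithmetic Todd genus. This transfer respects weights and is characterized by axioms which involve no spectral theory. In positive degrees the $R$-genus contributes over open bases, but not over projective ones.
\end{abstract}

\tableofcontents

\section{Introduction}

A differential extension of a cohomology theory records a class together with a differential form representing its real image. Its wrong-way maps can often be constructed in two ways. One uses spectral theory along the fibres, and the other uses only formal properties of the theory. A differential index theorem states that the results agree. It is much finer than the underlying index theorem, since it evaluates secondary spectral invariants.

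\bigskip

For the algebraic $K$-theory of a number ring this problem was formulated by Bunke and Gepner \cite{BG}. Their transfer index conjecture concerns bundles of closed manifolds and compares Bismut--Lott torsion with the Becker--Gottlieb transfer. Bunke and Tamme \cite{BT} extended differential algebraic $K$-theory to regular arithmetic schemes. In that generality there is a second kind of fibre bundle, namely a projective morphism of schemes, and the relevant invariant is holomorphic torsion. The present paper proves the index theorem for these bundles. Bundles of manifolds are not treated here.

For $K_0$ the statement is the arithmetic Riemann--Roch theorem. It was proved by Gillet and Soul\'e \cite{GS2} for the determinant of cohomology, and then for the whole Chern character, see \cite{Fa}, \cite{Ro1}, \cite{GRS}, \cite{BFL2}.

Higher arithmetic $K$-groups were proposed by Deligne \cite{De} and Soul\'e \cite{So2}. Building on Burgos and Wang \cite{BW}, Roessler \cite{Ro2} extended analytic torsion to higher $K$-theory. For proper varieties Takeda \cite{Ta} defined the groups with arbitrary curvature and their direct images, and Feliu \cite{Fe} constructed Adams operations. Tang \cite{Tang} studied transitivity and proved a Lefschetz formula for the groups with vanishing curvature. On the homotopy theoretic side, Holmstrom and Scholbach \cite{HS}, \cite{Sch} proved a Riemann--Roch theorem for the groups with vanishing curvature. Their direct image is defined motivically and does not involve torsion. To our knowledge, no Grothendieck--Riemann--Roch formula for the direct image defined by torsion was known in positive degree.

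\bigskip

Let us describe the result. An \emph{arithmetic variety} is a regular scheme which is flat and quasi-projective over $\Z$. A morphism of arithmetic varieties is \emph{admissible} if it is projective, flat, and smooth over $\Q$. \emph{All $K$-groups, $K$-theory spectra and Chow groups are tensored with $\Q$.}

Let $D(X)$ be the real Deligne complex of forms on $X(\C)$, and let $r$ be the regulator. The differential algebraic $K$-groups fit into exact sequences
\begin{equation}\label{seq}
K_{n+1}(X)\xrightarrow{r}D_{n+1}(X)/\im(d)\xrightarrow{a}\hK_n(X)\xrightarrow{I}K_n(X)\to0\ .
\end{equation}
They are modules over the arithmetic Chow ring $\hCH(X)$. We construct a weight decomposition
$$\widehat{\ch}:\hK_n(X)\xrightarrow{\cong}\bigoplus_p\hH^{2p-n}(X,p)\ ,$$
whose summands are differential extensions of the motivic cohomology groups.

Let $f:X\to Y$ be admissible of relative dimension $m$. A K\"ahler metric on $X(\C)$ and the torsion forms of Bismut and K\"ohler \cite{BK} give the \emph{analytic index}
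$$f_*:\hK_n(X)\to\hK_n(Y)\ .$$
On the other hand we show that there is a unique \emph{transfer}
$$f_!:\hH^{i}(X,p)\to\hH^{i-2m}(Y,p-m)$$
which extends the integration of forms and obeys the projection formula for divisors and projective bundles (Theorem \ref{transfer}). It does not depend on a metric. We write $\mathsf R$ for the $R$-genus of Gillet and Soul\'e.

\begin{theorem}\label{intro}
For every admissible morphism $f:X\to Y$, every conjugation invariant K\"ahler metric on $X(\C)$, and every $n\ge0$ the following diagram commutes:
$$\xymatrix@C=5cm{\hK_n(X)\ar[d]_{f_*}\ar[r]^-{\widehat{\Td}(\bar T_f)\,(1-a(\mathsf R(T_f)))\cdot\widehat{\ch}}&\bigoplus_p\hH^{2p-n}(X,p)\ar[d]^{f_!}\\
\hK_n(Y)\ar[r]^-{\widehat{\ch}}&\bigoplus_p\hH^{2p-n}(Y,p)\ .}$$
\end{theorem}

The proof uses the case $n=0$. The difficulty is that the comparison theorems for analytic torsion are identities modulo exact forms. A class in $K_n$ is given by bundles over $X\times(\PP^1)^n$ with matching faces. A direct approach would therefore need primitives for these identities which are compatible with all faces. We avoid them by a rigidity theorem (Theorem \ref{rigid}). It says that a natural family of closed forms vanishes on all higher $K$-groups if it vanishes on $K_0$ after every smooth projective base change. The point is to base change along $f$ itself. Every higher class is then the push-forward of a product of a class from the base with the diagonal, and the diagonal lies in $K_0$.

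\bigskip

The paper is organized as follows.
\begin{enumerate}
\item In Section \ref{s2} we construct the groups $\hK_n(X)$ from hermitian bundles and explain how natural forms define maps between them.
\item In Section \ref{s3} we state the axioms for the transfer and prove its uniqueness.
\item In Section \ref{s4} we define the analytic index, prove the rigidity theorem and the index theorem, and discuss consequences.
\item Section \ref{s5} contains the homotopy theoretic proofs postponed in Section \ref{s2}.
\end{enumerate}

\section{Differential algebraic $K$-theory of arithmetic varieties}\label{s2}

The construction below is a variant of the ones in \cite{BW} and \cite{Ta}. We give it from scratch, and nothing depends on a comparison with those papers.

\subsection{Forms and the arithmetic Chow ring}

In this subsection we fix notation. Let $X$ be an arithmetic variety or a smooth quasi-projective variety over $\Q$. All forms and metrics on $X(\C)$ are assumed to be invariant under complex conjugation. We impose no growth conditions. We set
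$$D_n(X):=\bigoplus_{p\in\Z}\mathcal D^{2p-n}(X,p)\ ,$$
where $\mathcal D^*(X,p)$ is the Deligne complex of smooth forms \cite{Bu}. The index $p$ is called the weight. Characteristic forms are normalized as in \cite{BFL1}. We use the following standard facts.
\begin{enumerate}
\item In weight $p$, the space $D_0$ consists of real $(p,p)$-forms and $D_1$ consists of real $(p-1,p-1)$-forms, up to powers of $2\pi i$. The differential $d:D_1\to D_0$ is $-2\partial\bar\partial$.
\item The complex $\mathcal D^*(X,p)$ computes the hypercohomology of $\R(p)\to\cO\to\dots\to\Omega^{p-1}$. It satisfies Zariski descent and the projective bundle formula.
\item There is a chain pairing $\bullet$ which adds weights. It is the wedge product if one factor is a closed element of $D_0$, and it is bilinear over such elements.
\item A proper submersion $f$ of relative dimension $m$ has a chain map $\int_f$ which lowers weights by $m$. Using currents, every proper map has a push-forward. The projection formula holds.
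\end{enumerate}

By \cite{GS1} the arithmetic Chern character identifies the arithmetic Grothendieck ring with $\hCH(X)=\bigoplus_p\hCH{}^p(X)$. Thus $\hCH(X)$ is generated by classes $[\bar V]$ of hermitian bundles and by the image of a homomorphism $a$ defined on $D_1(X)/\im(d)$. The relations are
\begin{equation}\label{rel}
[\bar V_1]-[\bar V_0]-[\bar V_2]=a(\widetilde{\ch}(\bar V_\bullet))
\end{equation}
for exact sequences $0\to V_0\to V_1\to V_2\to0$. The Bott--Chern class $\widetilde{\ch}$ is characterized by three properties \cite{BGS}. It is natural, it vanishes on orthogonally split sequences, and it satisfies $d\,\widetilde{\ch}(\bar V_\bullet)=\ch(\bar V_1)-\ch(\bar V_0)-\ch(\bar V_2)$.

\subsection{The regulator and the groups $\hK_n$}

In this subsection we represent $K$-theory by a complex on which Chern character forms define a chain map.

The group $\Gamma_k:=(\Z/2)^k\rtimes\Sigma_k$ acts on $\square^k:=(\PP^1)^k$ by inversions $t\mapsto t^{-1}$ and permutations. Let $\mathrm{sgn}$ be the character which is $-1$ on inversions and transpositions. For a presheaf $F$ of rational chain complexes we form the total complex
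$$LF(T):=\bigoplus_{k\ge0}\big(F(T\times\square^k)\otimes_{\Gamma_k}\mathrm{sgn}\big)[k]\ .$$
The cubical differential is $\sum_i(-1)^{i-1}(\partial_i^0-\partial_i^\infty)$, and Koszul signs are understood. The functor $L$ has the following properties.
\begin{enumerate}
\item[(L1)] It preserves quasi-isomorphisms and homotopy colimits. Concatenation of cubes gives a chain map $LLF\to LF$.
\item[(L2)] The inclusion $F\to LF$ is a quasi-isomorphism for $F=D$ and for $K$-theory. Indeed, by the projective bundle formula inversions act trivially on homology, so the summands with $k>0$ are acyclic.
\item[(L3)] A map $H:F\to F'(-\times\PP^1)$ gives a chain homotopy between $L(H_{|0})$ and $L(H_{|\infty})$. One uses the new copy of $\PP^1$ as the first coordinate of the cube.
\end{enumerate}

Let $q:Z\to Y$ be admissible. A \emph{test scheme} is a smooth projective scheme $T$ over $Y$ or over $Y_\Q$, and we write $Z_T:=Z\times_YT$. We fix a finite, possibly empty, set of vector bundles $e$ on $Z$. Let $\cA(T)$ be the exact category of vector bundles $E$ on $Z_T$ such that none of the $E\otimes e$ has higher cohomology on the fibres of $Z_T\to T$.

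We let $\bar K(\cA)(T)$ be the rational group completion of the groupoid of hermitian bundles in $\cA(T)$ and isometries, with respect to the orthogonal sum. We replace stacks by strict presheaves and rational spectra by functorial chain models. The following is proved in Subsection \ref{pfmodel}.

\begin{prop}\label{model}
The natural maps $L\bar K(\cA)(T)\to LK(Z_T)\leftarrow K(Z_T)$ are equivalences.
\end{prop}

For $Z=Y=T=X$ and no acyclicity condition we denote the complex on the left by $C(X)$. The Chern character form is a homomorphism from $\pi_0\bar K(\cA)$ to closed elements of $D_0$. Applying $L$ gives a chain map
$$r:C(X)\to LD(X)\ ,$$
and hence a natural map $r:K\to D$. By Lemma \ref{yoneda} it is the Beilinson regulator with values in analytic Deligne cohomology.

\begin{ddd}
For $n\ge0$ the group $\hK_n(X)$ consists of pairs $(x,\omega)$, where $x\in C_n(X)$ is a cycle, $\omega\in LD_{n+1}(X)$, and the curvature
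$$R(x,\omega):=r(x)+d\omega$$
belongs to $D_n(X)$. We divide by the pairs $(dy,d\alpha-r(y))$. We set $I(x,\omega):=[x]$, and $a(\omega):=(0,\omega)$ for $\omega\in D_{n+1}(X)$.
\end{ddd}

By (L2) this group is $\pi_0$ of the pull-back of
\begin{equation}\label{pull}
\Sigma^{-n}K(X)\to\Sigma^{-n}D(X)\leftarrow\ker(d_{|D_n(X)})\ .
\end{equation}
In particular we have the exact sequence \eqref{seq}, and $R\circ a=d$.

\subsection{Transformations defined by forms}

In this subsection we describe the maps between the groups $\hK_n$ which occur in this paper, and we explain how to compare two of them. We keep $q:Z\to Y$ and $\cA$ as above.

\begin{ddd}
A \emph{hermitian functor} is a family of exact functors $F$ from $\cA(T)$ to vector bundles on $T$, together with a rule which turns metrics on $E$ into metrics on $F(E)$. We require compatibility, up to natural isometry, with base change, with orthogonal sums, and with tensoring by hermitian bundles on $T$.

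A \emph{natural form} associates an element $\phi(\bar E)\in LD_1(T)$ to each isometry class of hermitian bundles in $\cA(T)$. It must commute with base change, be additive on orthogonal sums, and satisfy
\begin{equation}\label{lin}
\phi(\bar E\otimes\bar V)=\phi(\bar E)\wedge\ch(\bar V)
\end{equation}
for hermitian bundles $\bar V$ on $T$.
\end{ddd}

By (L1) a natural form extends to a map $\phi:L\bar K(\cA)(T)\to LD(T)$ of degree one. If all $\phi(\bar E)$ are closed, then this is a chain map. By Proposition \ref{model} it then induces
$$\phi_*:K_n(Z_T)\to H_{n+1}(D(T))\ .$$

A \emph{triple} $(F,u,\tau)$ consists of an integral linear combination $F$ of hermitian functors, a natural chain map $u:D(Z_T)\to D(T)$, and a natural form $\tau$ with
$$d\tau(\bar E)=u(\ch(\bar E))-\ch(F(\bar E))\ .$$
Then $\tau$ extends to a chain homotopy between $u\circ r$ and $r\circ F$. By Proposition \ref{model} we may use $L\bar K(\cA)(Y)$ in place of $C(Z)$. The triple therefore induces a homomorphism
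\begin{equation}\label{ind}
\hK_n(Z)\to\hK_n(Y)\ ,\qquad(x,\omega)\mapsto(F(x),u(\omega)+\tau(x))\ .
\end{equation}

Next we recall the transgression of an exact sequence $\bar V_\bullet$ of hermitian bundles on $T$. Let $s$ be the coordinate section of $\cO(1)$ which vanishes at $\infty$. On $T\times\PP^1$ we form
$$\tr(V_\bullet):=(V_0(1)\oplus V_1)/V_0\ ,$$
where $V_0$ maps to $V_0(1)$ by $-s$. This bundle is $V_1$ away from $\infty$ and $V_0\oplus V_2$ at $\infty$. The orthogonal complement of $V_0$ in $V_1$ identifies it smoothly with $V_0(1)\oplus V_2$.

We fix an inversion invariant metric on $\cO(1)$ with $|s|=1$ for $|t|\le1/2$. We also fix a radial cut-off function $\chi$ supported in this disc with $\chi(0)=1$. We give $\tr(V_\bullet)$ the metric $\chi h^{V_1}+(1-\chi)h^{V_0(1)\oplus V_2}$. The construction commutes with base change, orthogonal sums, and tensor products with hermitian bundles on $T$. The element
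$$\beta(\bar V_\bullet):=\ch(\tr(\bar V_\bullet))\in LD_1(T)$$
has boundary $\ch(\bar V_1)-\ch(\bar V_0)-\ch(\bar V_2)$. By (L2) it is homologous to a unique element of $D_1(T)/\im(d)$. This element is natural. It vanishes for orthogonally split sequences, because the form is then inversion invariant. Hence
\begin{equation}\label{bc}
\beta(\bar V_\bullet)\equiv\widetilde{\ch}(\bar V_\bullet)\quad\text{modulo boundaries in }LD(T)\ .
\end{equation}

\begin{lem}\label{compare}
Let $(F,u,\tau)$ and $(F',u,\tau')$ be triples with the same $u$. Assume that $F-F'=F_1-F_0-F_2$ for an exact sequence $F_\bullet$ of hermitian functors. Then
$$\phi(\bar E):=\tau(\bar E)-\tau'(\bar E)+\beta(F_\bullet(\bar E))$$
is a closed natural form, and the two induced maps differ by $a\circ\phi_*\circ I$.
\end{lem}
\begin{proof}
The boundaries of the three terms add up to zero. By (L3) the functor $\tr(F_\bullet)$ gives a chain homotopy $H$ from $F'$ to $F$ with $r\circ H=\beta(F_\bullet)$. The natural isometries at its two ends do not contribute, since $r$ factors over isometry classes. The difference of the images of $(x,\omega)$ is therefore
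$$(dH(x),\tau(x)-\tau'(x))=(0,\tau(x)-\tau'(x)+rH(x))=(0,\phi(x))\ .\qedhere$$
\end{proof}

\subsection{Products and weights}

We now take $Z=Y=X$. A hermitian bundle $\bar V$ acts on $\hK_n(X)$ by the triple $(\bar V\otimes-,\ch(\bar V)\wedge-,0)$. A form $\eta\in D_1(X)$ acts by the triple $(0,d\eta\wedge-,\eta\wedge\ch)$. Since $d(\eta\bullet\omega)=d\eta\wedge\omega-\eta\bullet d\omega$, the latter action is
\begin{equation}\label{aeta}
a(\eta)\cdot x=a(\eta\bullet R(x))\ .
\end{equation}

\begin{lem}
These operations make $\hK_n(X)$ a module over $\hCH(X)$, naturally in $X$.
\end{lem}
\begin{proof}
Let $\eta$ represent $\widetilde{\ch}(\bar V_\bullet)$. By Lemma \ref{compare} the failure of the relation \eqref{rel} is measured by the natural form $(\beta(\bar V_\bullet)-\eta)\wedge\ch(\bar E)$. Its first factor is a boundary by \eqref{bc}, so it induces zero on homology. Associativity holds on generators by \eqref{aeta} and the bilinearity of $\bullet$.
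\end{proof}

The map $\hCH(X)\to\hK_0(X)$, $e\mapsto e\cdot[\bar\cO]$, is an isomorphism, since both groups fit into the sequence \eqref{seq}, see \cite{GS1}. Let $K_n^{(p)}(X)$ denote the Adams eigenspace of weight $p$. This is Beilinson's motivic cohomology group $H^{2p-n}(X,\Q(p))$.

\begin{theorem}\label{weights}
There is a natural finite decomposition
$$\hK_n(X)=\bigoplus_p\hH^{2p-n}(X,p)$$
with the following properties.
\begin{enumerate}
\item The maps $I$, $R$ and $a$ preserve weights.
\item For $n=0$ it is the decomposition of $\hCH(X)$ by codimension.
\item Multiplication by $\hCH{}^q(X)$ raises weights by $q$.
\end{enumerate}
\end{theorem}

The proof is given in Subsection \ref{pfweights}. From now on we suppress $\widehat{\ch}$ and regard $\hK_n(X)$ as a graded group.

\section{Transfers in differential motivic cohomology}\label{s3}

\subsection{The axioms}

In this subsection we define transfers and state their main properties. We fix an arithmetic vari $Y$. Let $q:Z\to Y$ and $q\circ g:Z'\to Y$ be admissible.

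We call $g:Z'\to Z$ \emph{elementary} if it is a projective bundle or the inclusion of a Cartier divisor. In the first case every $e\in\hCH(Z')$ is called \emph{allowed}. In the second case we call $e$ allowed if its underlying class in $K_0(Z')$ comes from $K_0(Z)$.

The push-forward of cycles and Green currents sends $e$ to an element
$$g_!(e)=e'+a(\theta)$$
of the arithmetic Chow group with currents \cite{BFL2}. Here $e'\in\hCH(Z)$, and $\theta$ is a current of the same type as the forms in $D_1(Z)$. For a projective bundle $\theta$ is smooth. For a divisor its wave front set lies in the conormal bundle of $Z'(\C)$. For example, $g_!(1)$ is the cycle $Z'$ with the zero Green current.

Since $Z'(\C)\to Y(\C)$ is a submersion, the integral $\int_q\theta\bullet\omega$ is smooth for smooth $\omega$, and it commutes with base change.

\begin{ddd}\label{axioms}
A \emph{differential transfer} over $Y$ is a family of homomorphisms $f_!:\hK_n(X)\to\hK_n(Y)$, one for each admissible $f:X\to Y$, with the following properties.
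\begin{enumerate}
\item[i.] $\id_!=\id$.
\item[ii.] $f_!(a(\omega))=a(\int_f\omega)$.
\item[iii.] If $g$ is elementary, $e$ is allowed, and $g_!(e)=e'+a(\theta)$, then for all $z\in\hK_n(Z)$
$$(q\circ g)_!(e\cdot g^*z)=q_!(e'\cdot z)+a\Big(\int_q\theta\bullet R(z)\Big)\ .$$
\end{enumerate}
\end{ddd}

By \eqref{aeta} and Axiom ii the right-hand side of the last equation depends only on $g_!(e)$. We denote it by $q_!(g_!(e)\cdot z)$.

\begin{theorem}\label{transfer}
For every $Y$ and $n\ge0$ there exists a unique differential transfer. It has the following properties.
\begin{enumerate}
\item If $f$ has relative dimension $m$, then $f_!$ lowers weights by $m$.
\item We have $(f'\circ f)_!=f'_!\circ f_!$ for composable admissible morphisms.
\item The map $f_!$ is linear over $\hCH(Y)$.
\end{enumerate}
\end{theorem}

We prove uniqueness in the next subsection and the rest in Subsection \ref{end}.

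\subsection{Uniqueness}

In this subsection we use the deformation to the normal cone, in the manner familiar from Riemann--Roch theorems for oriented theories, see e.g.\ \cite{Pa}. We state the argument abstractly because we need it several times. The base $Y$ may also be the generic fibre of an arithmetic variety. In that case admissible means smooth and projective.

By a \emph{Gysin theory} $M$ we mean a contravariant functor on admissible $Y$-schemes with a $K_0$-module structure and with functorial push-forwards. We require both projection formulas, and base change for closed embeddings in transversal squares. We further require that, for a projective bundle $g:T'\to T$, the elements $e\cdot g^*z$ generate $M(T')$. The functors $T\mapsto K_n(T)$ and, over $Y_\Q$, $T\mapsto K_n(Z_T)$ are Gysin theories.

\begin{lem}\label{dev}
Let $\delta_T:M(T)\to B$ be homomorphisms to an abelian group. Assume that
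$$\delta_{T'}(e\cdot g^*z)=\delta_T(g_*(e)\cdot z)$$
holds for projective bundles $g:T'\to T$ and all $e\in K_0(T')$, and for inclusions $g$ of admissible divisors and $e=1$. Then $\delta_T=\delta_Y\circ f_*$ for every admissible $f:T\to Y$.
\end{lem}
\begin{proof}
For a projective bundle $g$ the assumption gives $\delta_{T'}=\delta_T\circ g_*$.

Choose a closed embedding $i:T\to P:=\PP^N_Y$, and let $\nu$ be its normal bundle. Let $W$ be the blow-up of $P\times\PP^1$ along $T\times\{\infty\}$. It is admissible, since the centre is regular, flat over $Y$, and smooth over $Y_\Q$. It contains the admissible divisors $P=P\times\{0\}$ and $E=\PP(\nu\oplus\cO)$. The embedding $j:T\times\PP^1\to W$ is transversal to both. It restricts to $i$ and to the zero section $s:T\to E$, respectively.

For $x\in M(T)$ we set $z:=j_*\mathrm{pr}^*x$. Then $z_{|P}=i_*x$ and $z_{|E}=s_*x$. Since $j^*\cO(P)\cong j^*\cO(E)$, we have $[\cO_P]\cdot z=[\cO_E]\cdot z$. Therefore
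$$\delta_T(x)=\delta_E(s_*x)=\delta_W([\cO_E]\cdot z)=\delta_W([\cO_P]\cdot z)=\delta_P(i_*x)=\delta_Y(f_*x)\ .\qedhere$$
\end{proof}

\begin{prop}\label{unique}
Let $\Delta_X:\hK_n(X)\to B$ be homomorphisms, one for each admissible $Y$-scheme $X$. Assume that $\Delta_Y=0$, that $\Delta_X\circ a=0$, and that
$$\Delta_{Z'}(e\cdot g^*z)=\Delta_Z(e'\cdot z)$$
in the situation of Axiom iii. Then all $\Delta_X$ vanish. In particular, a differential transfer is unique.
\end{prop}
\begin{proof}
By \eqref{seq} the map $\Delta_X$ factors over $K_n(X)$. Let $\Td(f)\in K_0(X)$ correspond to the Todd class of the virtual tangent bundle of $f:X\to Y$. By the classical Grothendieck--Riemann--Roch theorem for elementary morphisms, the maps $\delta_X(x):=\Delta_X(\Td(f)\cdot x)$ satisfy the assumption of Lemma \ref{dev}. Hence they vanish. Since $\Td(f)$ is a unit, so does $\Delta_X$.

For the last assertion take for $\Delta$ the difference of two transfers. The terms involving $\theta$ cancel.
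\end{proof}

\section{A transfer index theorem}\label{s4}

\subsection{The analytic index and the statement of the theorem}

Let $f:X\to Y$ be admissible, and choose a K\"ahler metric on $X(\C)$. Every base change of $f$ to a test scheme is then a K\"ahler fibration. We write $\Td_f$ for the Todd form of the vertical tangent bundle.

Let $\cA(T)$ consist of the fibrewise acyclic bundles on $X_T$. Since $f$ is flat, the direct image with the $L^2$-metric is a hermitian functor. The torsion form of Bismut and K\"ohler \cite{BK} is an element $\mathcal T_f(\bar E)\in D_1(T)$. We normalize it so that
$$d\mathcal T_f(\bar E)=\int_f\ch(\bar E)\wedge\Td_f-\ch(f_*\bar E)\ .$$

The torsion form is a natural form. Indeed, it is built from the superconnection and the number operator of the fibration, and these commute with base change and orthogonal sums. Tensoring with a bundle $\bar V$ from the base adds the curvature of $\bar V$, as a commuting summand, to the curvature of the superconnection. This gives \eqref{lin}.

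\begin{ddd}
The \emph{analytic index} $f_*:\hK_n(X)\to\hK_n(Y)$ is the map \eqref{ind} induced by the triple $\big(f_*,\int_f-\wedge\Td_f,\mathcal T_f\big)$.
\end{ddd}

By construction we have $\id_*=\id$ and
\begin{equation}\label{fa}
f_*(a(\omega))=a\Big(\int_f\omega\wedge\Td_f\Big)\ .
\end{equation}
The arithmetic Todd genus of \cite{GS2}, \cite{GRS} is the unit
$$\Td^A(f):=\widehat{\Td}(\bar T_f)\,\big(1-a(\mathsf R(T_f))\big)\in\hCH(X)\ .$$
Its curvature is $\Td_f$. We can now restate Theorem \ref{intro}.

\begin{theorem}\label{main}
For all $n\ge0$ and $x\in\hK_n(X)$ we have
$$f_*(x)=f_!\big(\Td^A(f)\cdot x\big)\ .$$
\end{theorem}

\subsection{Rigidity of natural forms}

This subsection contains the main step of the proof.

\begin{theorem}\label{rigid}
Let $q:Z\to Y$ be admissible, and let $\phi$ be a closed natural form. Assume that $\phi(\bar E)$ is a boundary in $LD(T)$ for every smooth projective $Y_\Q$-scheme $T$ and every hermitian bundle $\bar E$ in $\cA(T)$. Then
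$$\phi_*:K_n(Z)\to H_{n+1}(D(Y))$$
vanishes for all $n\ge0$.
\end{theorem}
\begin{proof}
The map factors over $K_n(Z_\Q)$. We therefore replace $Z$ and $Y$ by their generic fibres, so that $Z$ is itself a test scheme. We write $\phi_T$ for the map $K_n(Z_T)\to H_{n+1}(D(T))$. It is natural in $T$. By \eqref{lin} we have
$$\phi_T(e\cdot x)=\ch(e)\cdot\phi_T(x)\qquad\text{for }e\in K_0(T)\ .$$

We first show that
\begin{equation}\label{prod}
\phi_T(\epsilon\cdot y)=0\qquad\text{for }\epsilon\in K_0(Z_T)\text{ and }y\in K_n(T)\ .
\end{equation}
We may assume that $\epsilon=[E]$ with $E\in\cA(T)$, and we choose a metric on $E$. Multiplication by $\epsilon$ is induced by the functors $\bar V\mapsto\bar E\otimes\bar V$ on hermitian bundles over $T\times\square^k$. Represent $y$ by a cycle in $C(T)$. By naturality and \eqref{lin}, the class $\phi_T(\epsilon\cdot y)$ is represented by the product of $\phi(\bar E)$ with the cycle $r(y)$. This product is formed by concatenating cubes and wedging with the Chern character forms which make up $r(y)$. Multiplication by $r(y)$ is a chain map, and $\phi(\bar E)$ is a boundary. This proves \eqref{prod}.

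For a test scheme $p:T\to Y$ we now set
$$\delta_T(x):=\int_p\Td(T_p)\cdot\phi_T(x)\in H_{n+1}(D(Y))\ .$$
Let $g:T'\to T$ be elementary. We use the projection formula in Deligne cohomology and the Grothendieck--Riemann--Roch theorem for $e\in K_0(T')$. They give
\begin{align*}
\delta_{T'}(e\cdot g^*z)&=\int_{p\circ g}\Td(T_{p\circ g})\,\ch(e)\cdot g^*\phi_T(z)\\
&=\int_p\Td(T_p)\,\ch(g_*e)\cdot\phi_T(z)=\delta_T(g_*(e)\cdot z)\ .
\end{align*}
So Lemma \ref{dev} applies to the Gysin theory $T\mapsto K_n(Z_T)$. For $T=Z$ it yields $\delta_Z=\phi_Y\circ\mathrm{pr}_{1*}$ on $K_n(Z\times_YZ)$.

Let $\cO_\Delta$ be the structure sheaf of the diagonal. Every $x\in K_n(Z)$ satisfies $x=\mathrm{pr}_{1*}([\cO_\Delta]\cdot\mathrm{pr}_2^*x)$. Hence
$$\phi_Y(x)=\delta_Z([\cO_\Delta]\cdot\mathrm{pr}_2^*x)\ ,$$
and the right-hand side vanishes by \eqref{prod}.
\end{proof}

\subsection{The projection formula for the analytic index}\label{projsec}

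In this subsection we recall the results in degree zero which we need, and we extend one of them to all degrees.

Let $g:Z'\to Z$ be elementary, and choose K\"ahler metrics on $Z(\C)$ and $Z'(\C)$. They determine a hermitian structure on the tangent complex $T_{q\circ g}\to g^*T_q$ of $g$. Its Todd form is $\Td_g:=\Td_{q\circ g}/g^*\Td_q$.

Let $\bar e$ be the trivial hermitian line bundle if $g$ is the inclusion of a divisor. If $g$ is a projective bundle, let $\bar e$ be $\cO(k)$ with any metric, where $k\ge0$. We have a resolution $0\to e_1\to e_0\to g_*e\to0$. It is $\cO(-Z')\to\cO$ in the first case and has $e_1=0$ in the second. We choose metrics on $e_0$ and $e_1$.

We let $\cA(T)$ consist of the bundles $E$ on $Z_T$ for which $E\otimes e_0$ and $E\otimes e_1$ are fibrewise acyclic. Then we have an exact sequence of hermitian functors
$$F_\bullet(E):\quad0\to q_*(E\otimes e_1)\to q_*(E\otimes e_0)\to(q\circ g)_*(g^*E\otimes e)\to0\ .$$

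Burgos Gil, Freixas i Montplet and Li\c tcanu \cite{BFL1} extend the torsion classes of Bismut and K\"ohler to all projective morphisms. Their classes are additive, compatible with transversal base change, transitive, and satisfy the projection formula. This rests on work of Bismut \cite{Bi} and Ma \cite{Ma}. In \cite{BFL2} they prove the arithmetic Riemann--Roch theorem for the resulting direct images. For our $g$ these results read as follows.

\begin{theorem}[\cite{BFL1}, \cite{BFL2}]\label{zero}
There is a current $\theta$ on $Z(\C)$, the torsion current of $g$ and $\bar e$, with the following properties. It is smooth for a projective bundle and has wave front set in the conormal bundle for a divisor.
\begin{enumerate}
\item $d\theta=g_*(\ch(\bar e)\wedge\Td_g)-\ch(\bar e_0)+\ch(\bar e_1)$.
\item For every test scheme $T$ and every $\bar E$ in $\cA(T)$ we have in $D_1(T)/\im(d)$
\begin{multline*}
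\mathcal T_{q\circ g}(g^*\bar E\otimes\bar e)=\mathcal T_q(\bar E\otimes\bar e_0)-\mathcal T_q(\bar E\otimes\bar e_1)\\+\int_q\theta\wedge\ch(\bar E)\wedge\Td_q+\widetilde{\ch}(F_\bullet(\bar E))\ .
\end{multline*}
\item There is a $\hCH(Z)$-linear direct image $g_*$ from $\hCH(Z')$ to the arithmetic Chow group of $Z$ with currents. It satisfies
$$g_*[\bar e]=[\bar e_0]-[\bar e_1]+a(\theta)\ ,\qquad g_*a(\eta)=a(g_*(\eta\wedge\Td_g))\ ,$$
and for all $c\in\hCH(Z')$
\begin{equation}\label{rr0}
\Td^A(q)\cdot g_*(c)=g_!\big(\Td^A(q\circ g)\cdot c\big)\ .
\end{equation}
\end{enumerate}
\end{theorem}

In accordance with \eqref{aeta} and \eqref{fa} we set, for a current $\theta$ of this kind,
$$q_*(a(\theta)\cdot z):=a\Big(\int_q(\theta\bullet R(z))\wedge\Td_q\Big)\ .$$

\begin{prop}\label{proj}
For every allowed $c\in\hCH(Z')$ and every $z\in\hK_n(Z)$ we have
$$(q\circ g)_*(c\cdot g^*z)=q_*(g_*(c)\cdot z)\ .$$
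\end{prop}
\begin{proof}
As a $\hCH(Z)$-module, the allowed classes are generated by the $a(\eta)$ and the $[\bar e]$ considered above. For $c=a(\eta)$ the assertion follows from \eqref{aeta}, \eqref{fa} and Fubini's theorem.

Let $c=[\bar e]$. The left-hand side is induced by the triple $(F_2,u,\tau')$, where
$$u(\omega):=\int_{q\circ g}g^*\omega\wedge\ch(\bar e)\wedge\Td_{q\circ g}\ ,\qquad\tau'(\bar E):=\mathcal T_{q\circ g}(g^*\bar E\otimes\bar e)\ .$$
By the calculation which gave \eqref{aeta}, the right-hand side is induced by the triple $(F_1-F_0,u,\tau)$, where
$$\tau(\bar E):=\mathcal T_q(\bar E\otimes\bar e_0)-\mathcal T_q(\bar E\otimes\bar e_1)+\int_q\theta\wedge\ch(\bar E)\wedge\Td_q\ .$$
The map $u$ is the same in both triples by Theorem \ref{zero}, 1.

By Lemma \ref{compare} the two sides differ by $a(\phi_*I(z))$ for the closed natural form $\phi=\tau-\tau'+\beta(F_\bullet)$. By Theorem \ref{zero}, 2.\ and \eqref{bc}, every value $\phi(\bar E)$ is a boundary. Hence $\phi_*=0$ by Theorem \ref{rigid}.
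\end{proof}

\begin{kor}\label{split}
If $g:Z'\to Z$ is a projective bundle over an arithmetic variety, then $g^*:\hK_n(Z)\to\hK_n(Z')$ is injective.
\end{kor}
\begin{proof}
Take $q=\id$ and $c=1$. The class $g_*(1)\in\hCH(Z)$ has rank one and is therefore a unit.
\end{proof}

Note that Theorem \ref{weights} has not been used so far.

\subsection{Proof of Theorems \ref{transfer} and \ref{main}}\label{end}

We choose a K\"ahler metric for every admissible $Y$-scheme and define
\begin{equation}\label{def}
f_!(x):=f_*\big(\Td^A(f)^{-1}\cdot x\big)\ .
\end{equation}
Axiom i is clear, and Axiom ii follows from \eqref{fa}.

Let $e$ be allowed. Then $c:=\Td^A(q\circ g)^{-1}e$ is allowed, because the normal bundle of a divisor extends to $Z$. By Proposition \ref{proj} and \eqref{rr0} we have
$$(q\circ g)_!(e\cdot g^*z)=q_*(g_*(c)\cdot z)=q_*\big(\Td^A(q)^{-1}g_!(e)\cdot z\big)=q_!(g_!(e)\cdot z)\ .$$
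This is Axiom iii, so a differential transfer exists. By Proposition \ref{unique} it does not depend on the metrics. Hence \eqref{def} holds for every metric, and this is Theorem \ref{main}.

Let $\psi$ be the automorphism which multiplies by $2^p$ in weight $p$. It acts on forms, on currents, on arithmetic Chow groups and, by Theorem \ref{weights}, on $\hK_n$. It commutes with $a$, with $R$, with pull-backs and with all products. The operations $\int_f$ and $g_!$ which occur in Definition \ref{axioms} lower weights by the relative dimension. Consequently the maps
$$2^{-m}\,\psi^{-1}\circ f_!\circ\psi\ ,$$
with $m$ the relative dimension on each component, again form a differential transfer. By uniqueness they coincide with $f_!$. This proves Assertion 1.\ of Theorem \ref{transfer}.

Assertions 2.\ and 3.\ follow from Proposition \ref{unique}. For fixed $f':Y\to Y'$ we apply it to $\Delta_X:=(f'\circ f)_!-f'_!\circ f_!$. For fixed $c\in\hCH(Y)$ we apply it to $\Delta_X(x):=f_!(f^*c\cdot x)-c\cdot f_!(x)$. In both cases the terms involving forms and currents cancel, by Fubini's theorem and the projection formula, respectively.\qed

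\subsection{Discussion of the index theorem}

\subsubsection{The $R$-genus}

By \eqref{aeta} the contribution of the $R$-genus to $f_*(x)$ is
\begin{equation}\label{rterm}
-a\Big(\int_f\Td(T_f)\cdot\mathsf R(T_f)\cdot r(I(x))\Big)\ ,
\end{equation}
where the product is taken in Deligne cohomology.

\begin{kor}
If $Y_\Q$ is projective and $n\ge1$, then $f_*(x)=f_!(\widehat{\Td}(\bar T_f)\cdot x)$.
\end{kor}
\begin{proof}
The manifold $X(\C)$ is compact and K\"ahler. By Hodge theory the groups $H_j(D(X))$ with $j\ge1$ map to zero in Betti cohomology. The kernel of the map from Deligne to Betti cohomology is an ideal of square zero. Since $\mathsf R(T_f)\in H_1(D(X))$, the term \eqref{rterm} vanishes.
\end{proof}

\begin{ex}
The assumption on $Y$ cannot be dropped. Let $Y:=\mathrm{Spec}\,\Z[t,t^{-1}]$ and $X:=\PP^1_Y$, and let $x\in\hK_1(X)$ lift the unit $t$. The fibre integral of $\mathsf R(T_f)$ is a real number $\lambda$. It is a non-zero multiple of $2\zeta'(-1)+\zeta(-1)\neq0$.

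The product $\lambda\cdot r(t)$ lies in $H^2_{\mathcal D}(\C^*,\R(2))\cong\C/\R(2)$. Up to sign it is the period $2\pi i\lambda$, so it is not zero. Since $K_2(Y)\otimes\Q=0$, the sequence \eqref{seq} shows that \eqref{rterm} does not vanish.
\end{ex}

\subsubsection{Torsion and Borel regulators}

In \cite{BG} the transfer index conjecture is used to predict that certain torsion invariants are regulators. Theorem \ref{main} has consequences of the same kind.

Let $Y$ be the spectrum of a ring of integers $\mathfrak o$, and let $j\ge1$. By Borel's theorem $K_{2j}(\mathfrak o)\otimes\Q=0$. Therefore
$$\hK_{2j}(Y)=H^1_{\mathcal D}(Y,\R(j+1))\big/r\big(K_{2j+1}(\mathfrak o)\otimes\Q\big)\ ,$$
and this group is concentrated in weight $j+1$. Let $x\in\hK_{2j}(X)$ have weight different from $j+1+m$. Then $f_*(\Td^A(f)^{-1}x)=0$. In view of \eqref{ind}, a combination of torsion forms over $(\PP^1)^{2j}$ and local integrals is thus the Borel regulator of an element of $K_{2j+1}(\mathfrak o)\otimes\Q$.

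\subsubsection{Flat classes}

The kernel $\hK_{n,flat}$ of the curvature is $\pi_n$ of the fibre of the regulator. By \eqref{aeta} it is a module over $K_0$. Lott's conjecture, as discussed in \cite{BG}, compares analytic and homotopy theoretic transfers on such groups for bundles of manifolds. Its holomorphic counterpart is the following.

\begin{kor}
Assume that $\hK_{n,flat}$ is given push-forwards $g_\sharp$ which make it a Gysin theory on admissible $Y$-schemes. Then $f_\sharp=f_*$ on flat classes for every admissible $f:X\to Y$.
\end{kor}
\begin{proof}
For flat $z$ the currents in Proposition \ref{proj} do not contribute. Hence Lemma \ref{dev} applies to $\delta_X:=f_*$.
\end{proof}

Push-forwards with these formal properties arise from modules over the motivic $K$-theory spectrum, as in \cite{HS}. We do not carry out the comparison of our model with the one used there.

\section{Technicalities}\label{s5}

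\subsection{Proof of Proposition \ref{model}}\label{pfmodel}

Let $K^\oplus$ denote the rational group completion with respect to the direct sum. The natural map factors as
$$\bar K(\cA)\to K^\oplus(\cA)\to K(\cA)\to K(Z_{-})\ .$$
We show that each of the three maps becomes an equivalence after applying $L$. The proposition then follows from (L2).

\emph{The third map.} Every bundle on $Z_T$ is a subbundle of a sum of copies of a high ample twist of itself. It therefore has a finite right resolution by objects of $\cA(T)$. The category $\cA(T)$ is closed under extensions, and under cokernels of subbundle inclusions between its objects. By Quillen's resolution theorem the third map is an equivalence.

\emph{The first map.} Let $\cA^{[k]}$ be the groupoid of bundles in $\cA$ with $k+1$ metrics $h_0,\dots,h_k$. These groupoids form the \v Cech nerve of the functor which forgets the metric. This functor is essentially surjective. Since group completion preserves realizations, we get
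$$K^\oplus(\cA)\simeq|K^\oplus(\cA^{[\bullet]})|\ .$$
The metrics $(h_0+|t|^2h_i)/(1+|t|^2)$ define a symmetric monoidal functor $\cA^{[k]}(T)\to\cA^{[k]}(T\times\PP^1)$. It connects the identity with the functor which replaces every $h_i$ by $h_0$. By (L3) the simplicial object $LK^\oplus(\cA^{[\bullet]})$ is essentially constant. Now apply (L1).

\emph{The second map.} Here we adapt an argument of Grayson \cite{Gr}, who uses affine simplices in place of $\square^k$. Let $S_k\cA$ be the category of admissible filtrations $E_1\subseteq\dots\subseteq E_k$ from Waldhausen's construction. Then
$$|K^\oplus(S_\bullet\cA)|\simeq\Sigma K(\cA)\ .$$
Taking the associated graded defines a simplicial map from $K^\oplus(S_\bullet\cA)$ to the bar construction of $K^\oplus(\cA)$. Its realization is a left inverse of the natural map $\Sigma K^\oplus(\cA)\to\Sigma K(\cA)$.

In simplicial degree $k$ this map has the section given by split filtrations. On $Z_T\times\PP^1$ we consider the filtration by the bundles
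$$\sum_{i\le l}E_i\otimes\cO((k-i)\infty)\ \subseteq\ E_k\otimes\cO(k\infty)\ ,\qquad l=1,\dots,k\ .$$
Its graded pieces are twists of the $E_i/E_{i-1}$, so it belongs to $S_k\cA(T\times\PP^1)$. It restricts to the given filtration at $0$ and to the split filtration on the associated graded at $\infty$. By (L3) the simplicial map becomes an equivalence in each degree after applying $L$. By (L1) the same holds for its realization.\qed

\subsection{Natural operations}

In this subsection we show that a natural operation on the groups $\hK_n$ is determined by its value on one hermitian line bundle. This is a version of the classification of additive operations by Riou \cite{Ri}, which follows the method of Gillet \cite{Gi}.

Let $S:=\PP^M_\Z$ for some $M\ge0$. We consider $K$ and $D$ as presheaves of rational spectra on the category $\cS$ of arithmetic varieties over $S$.

\begin{lem}\label{yoneda}
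Evaluation on $\cO(1)$ gives isomorphisms
$$\pi_j\Map_{\cS}(K,D)\xrightarrow{\cong}\lim_NH_j\big(D(S\times\PP^N)\big)\ .$$
\end{lem}
\begin{proof}
The presheaf $D$ satisfies Zariski descent on schemes of finite dimension. Hence the mapping spectrum is unchanged if we replace $K$ by a stalkwise equivalent presheaf. Locally $K$ is the sum of the constant sheaf $\Q$ and of the rationalization of a connected spectrum $\tilde K$. The infinite loop space of $\tilde K$ has the homology of $BGL$.

The rational homology of a connected infinite loop space is the free graded commutative algebra on its homotopy. The doubling map acts by $2^k$ on the $k$-th symmetric power. Thus $\tilde K\otimes\Q$ is the direct summand of $\Q[BGL]$ on which $V\mapsto V\oplus V$ acts with eigenvalue $2$.

Maps from $\Q[BGL]$ to $D$ are computed by the Deligne cohomology of the simplicial schemes $S\times B_\bullet GL_r$. By Bott's calculation \cite{Bo} of the cohomology of the sheaves of forms on $B_\bullet GL_r$, it does not matter whether growth conditions are imposed. The result is the ring of power series over $H_*(D(S))$ in the classes $\ch_1,\ch_2,\dots$.

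Doubling multiplies each $\ch_i$ by $2$. Together with the rank we obtain
$$\pi_j\Map_\cS(K,D)\cong\prod_{i\ge0}H_j(D(S))\cdot\ch_i\ .$$
The assertion now follows from the projective bundle formula.
\end{proof}

A \emph{natural square} consists of an endomorphism $\chi$ of $K$, a natural chain endomorphism $u$ of $D$, and a homotopy between $u\circ r$ and $r\circ\chi$. By the description \eqref{pull} it induces natural endomorphisms of all $\hK_n$.

Changing the homotopy by $\gamma\in\pi_1\Map_\cS(K,D)$ changes these endomorphisms by $a\circ\gamma_*\circ I$. Moreover $K_1(S\times\PP^N)\otimes\Q=0$, so $a$ is injective on $H_1(D(S\times\PP^N))$. Let $\bar\cO(1)$ carry the Fubini--Study metric. Then Lemma \ref{yoneda} implies:

\begin{kor}\label{ops}
\begin{enumerate}
\item Consider two natural squares with homotopic $\chi$ and equal $u$. If they agree on $[\bar\cO(1)]\in\hK_0(S\times\PP^N)$ for all $N$, then they induce the same maps on all $\hK_n$.
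\item By changing the homotopy in a natural square, its values on these classes can be made equal to any compatible system with the same images under $I$ and $R$.
\end{enumerate}
\end{kor}

\subsection{Proof of Theorem \ref{weights}}\label{pfweights}

By \cite{Ri} the presheaf $K$ has endomorphisms $\pi_p$ and $\psi$ which induce the projections onto $K_n^{(p)}$ and the second Adams operation. Up to homotopy the $\pi_p$ are orthogonal idempotents, $\psi\pi_p=2^p\pi_p$, and $\psi$ is multiplicative. For fixed $X$ and $n$ only finitely many weights occur in $K_n(X)$, see \cite{So1}. We use the same letters for the corresponding operators on $D$ and on $\hCH$.

Let $\chi$ be one of these operations. The maps $\chi\circ r$ and $r\circ\chi$ agree on $\cO(1)$, so they are homotopic by Lemma \ref{yoneda}. By Corollary \ref{ops}, 2.\ we can choose the homotopy so that the induced operation $\hat\chi$ agrees on $[\bar\cO(1)]$ with the operator $\chi$ of $\hCH(\PP^N_\Z)$. By construction $\hat\chi$ is compatible with $I$, $R$ and $a$.

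We claim that $\hat\chi=\chi$ on all of $\hCH(X)$. The difference is natural and vanishes on the image of $a$, so it factors over $K_0(X)$. It vanishes on $\cO(1)$ and hence on all globally generated line bundles. After pull-back to an iterated projective bundle, every class in $K_0(X)$ is a linear combination of such line bundles. The claim follows from Corollary \ref{split}.

By the claim and Corollary \ref{ops}, 1.\ the $\hat\pi_p$ are orthogonal idempotents on $\hK_n(X)$, and $\hat\psi\hat\pi_p=2^p\hat\pi_p$. For large $l$ the idempotent $1-\sum_{p=0}^l\hat\pi_p$ induces zero on $K_n(X)$ and on $D_{n+1}(X)$. By \eqref{seq} its square is zero, so it vanishes. We set
$$\hH^{2p-n}(X,p):=\im(\hat\pi_p)\ .$$
This is the eigenspace of $\hat\psi$ for the eigenvalue $2^p$. We have obtained a finite decomposition with Properties 1.\ and 2.

For Property 3.\ we must show that
$$\hat\psi(e\cdot x)=\psi(e)\cdot\hat\psi(x)\qquad\text{for }e\in\hCH(X)\ ,\ x\in\hK_n(X)\ .$$
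For $e=a(\eta)$ this follows from \eqref{aeta}.

Assume next that $e$ is the pull-back of $[\bar\cO(1)]$ along a morphism $X\to S=\PP^M_\Z$. Then $\psi(e)=e^2$. As functions of $x$, both sides are induced by natural squares over $S$. Their maps on $K$ are homotopic and their maps on $D$ are equal. They agree in degree zero because $\hCH$ is a graded ring. So they agree in all degrees by Corollary \ref{ops}, 1.

After pull-back to an iterated projective bundle, every $e$ is a linear combination of classes of these two kinds. The general case now follows from Corollary \ref{split}.\qed

\begin{thebibliography}{BFL14b}

\bibitem[BFL14a]{BFL1} J.I. Burgos Gil, G. Freixas i Montplet, and R. Li\c tcanu. Generalized holomorphic analytic torsion. {\em J. Eur. Math. Soc.}, 16:463--535, 2014.

\bibitem[BFL14b]{BFL2} J.I. Burgos Gil, G. Freixas i Montplet, and R. Li\c tcanu. The arithmetic Grothendieck--Riemann--Roch theorem for general projective morphisms. {\em Ann. Fac. Sci. Toulouse Math. (6)}, 23:513--559, 2014.

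\bibitem[BG13]{BG} U. Bunke and D. Gepner. Differential function spectra, the differential Becker--Gottlieb transfer, and applications to differential algebraic $K$-theory. arXiv:1306.0247, 2013.

\bibitem[BGS88]{BGS} J.-M. Bismut, H. Gillet, and C. Soul\'e. Analytic torsion and holomorphic determinant bundles I. {\em Comm. Math. Phys.}, 115:49--78, 1988.

\bibitem[Bis97]{Bi} J.-M. Bismut. Holomorphic families of immersions and higher analytic torsion forms. {\em Ast\'erisque}, 244, 1997.

\bibitem[BK92]{BK} J.-M. Bismut and K. K\"ohler. Higher analytic torsion forms for direct images and anomaly formulas. {\em J. Algebraic Geom.}, 1:647--684, 1992.

\bibitem[Bot73]{Bo} R. Bott. On the Chern--Weil homomorphism and the continuous cohomology of Lie groups. {\em Adv. Math.}, 11:289--303, 1973.

\bibitem[BT15]{BT} U. Bunke and G. Tamme. Regulators and cycle maps in higher-dimensional differential algebraic $K$-theory. {\em Adv. Math.}, 285:1853--1969, 2015.

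\bibitem[Bur97]{Bu} J.I. Burgos. Arithmetic Chow rings and Deligne--Beilinson cohomology. {\em J. Algebraic Geom.}, 6:335--377, 1997.

\bibitem[BW98]{BW} J.I. Burgos and S. Wang. Higher Bott--Chern forms and Beilinson's regulator. {\em Invent. Math.}, 132:261--305, 1998.

\bibitem[Del87]{De} P. Deligne. Le d\'eterminant de la cohomologie. {\em Contemp. Math.}, 67:93--177, 1987.

\bibitem[Fal92]{Fa} G. Faltings. {\em Lectures on the arithmetic Riemann--Roch theorem}. Princeton University Press, 1992.

\bibitem[Fel10]{Fe} E. Feliu. Adams operations on higher arithmetic $K$-theory. {\em Publ. Res. Inst. Math. Sci.}, 46:115--169, 2010.

\bibitem[Gil81]{Gi} H. Gillet. Riemann--Roch theorems for higher algebraic $K$-theory. {\em Adv. Math.}, 40:203--289, 1981.

\bibitem[Gra95]{Gr} D. Grayson. Weight filtrations via commuting automorphisms. {\em $K$-Theory}, 9:139--172, 1995.

\bibitem[GRS08]{GRS} H. Gillet, D. R\"ossler, and C. Soul\'e. An arithmetic Riemann--Roch theorem in higher degrees. {\em Ann. Inst. Fourier}, 58:2169--2189, 2008.

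\bibitem[GS90]{GS1} H. Gillet and C. Soul\'e. Characteristic classes for algebraic vector bundles with hermitian metric I, II. {\em Ann. of Math.}, 131:163--238, 1990.

\bibitem[GS92]{GS2} H. Gillet and C. Soul\'e. An arithmetic Riemann--Roch theorem. {\em Invent. Math.}, 110:473--543, 1992.

\bibitem[HS15]{HS} A. Holmstrom and J. Scholbach. Arakelov motivic cohomology I. {\em J. Algebraic Geom.}, 24:719--754, 2015.

\bibitem[Ma99]{Ma} X. Ma. Formes de torsion analytique et familles de submersions I. {\em Bull. Soc. Math. France}, 127:541--621, 1999.

\bibitem[Pan04]{Pa} I. Panin. Riemann--Roch theorems for oriented cohomology. In {\em Axiomatic, enriched and motivic homotopy theory}, pages 261--333. Kluwer, 2004.

\bibitem[Rio10]{Ri} J. Riou. Algebraic $K$-theory, $\mathbf A^1$-homotopy and Riemann--Roch theorems. {\em J. Topol.}, 3:229--264, 2010.

\bibitem[Roe99a]{Ro1} D. Roessler. An Adams--Riemann--Roch theorem in Arakelov geometry. {\em Duke Math. J.}, 96:61--126, 1999.

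\bibitem[Roe99b]{Ro2} D. Roessler. Analytic torsion for cubes of vector bundles and Gillet's Riemann--Roch theorem. {\em J. Algebraic Geom.}, 8:497--518, 1999.

\bibitem[Sch15]{Sch} J. Scholbach. Arakelov motivic cohomology II. {\em J. Algebraic Geom.}, 24:755--786, 2015.

\bibitem[Sou85]{So1} C. Soul\'e. Op\'erations en $K$-th\'eorie alg\'ebrique. {\em Canad. J. Math.}, 37:488--550, 1985.

\bibitem[Sou92]{So2} C. Soul\'e, with D. Abramovich, J.-F. Burnol, and J. Kramer. {\em Lectures on Arakelov geometry}. Cambridge University Press, 1992.

\bibitem[Tak05]{Ta} Y. Takeda. Higher arithmetic $K$-theory. {\em Publ. Res. Inst. Math. Sci.}, 41:599--681, 2005.

\bibitem[Tan21]{Tang} S. Tang. An arithmetic Lefschetz--Riemann--Roch theorem. With an appendix by X. Ma. {\em Proc. Lond. Math. Soc.}, 122, 2021.

\end{thebibliography}
\end{document}
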